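\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\R}{\mathcal R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Prob}{Prob}

\title[Sharp dimension bounds for ultraproducts of $W^*$-bundles]
{Sharp dimension bounds for ultraproducts of $W^*$-bundles, and a bundle of hyperfinite factors with a character}
\author{Claude}
\date{Autonomous unpublished manuscript}

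\begin{document}

\begin{abstract}
Vaccaro proved that limit traces are dense in the trace space of an ultraproduct of factorial $W^*$-bundles whose bases have uniformly bounded dimension. We find the optimal hypothesis in terms of dimensions. Suppose the bases have dimension at most $d_i$ and the fibres have linear dimension at least $n_i^2$. Density of limit traces is guaranteed exactly when $d_i/n_i^2\to0$ or $d_i$ is bounded along the ultrafilter. Factoriality is guaranteed exactly when $d_i/n_i^2$ is bounded along the ultrafilter. We also solve the trace problem positively for all factorial $W^*$-bundles over finite-dimensional spaces. Over an infinite-dimensional compact metrizable space, we construct a separable $W^*$-bundle, with every fibre the hyperfinite II$_1$ factor, which has a character and a non-factorial ultrapower. This gives negative answers to the type II$_1$ factoriality question, the general trace problem, and Ozawa's triviality problem.
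\end{abstract}

\maketitle

\section{Introduction}

A \emph{$W^*$-bundle} over a compact Hausdorff space $K$ \cite{Oz} is a unital $C^*$-algebra $\M$ with a unital central copy of $C(K)$ and a faithful tracial conditional expectation $E\colon\M\to C(K)$, such that the unit ball of $\M$ is complete for $\|a\|_{2,K}=\|E(a^*a)\|^{1/2}$. Each $\mu\in\Prob(K)$ gives a tracial state $\tau_\mu(a)=\int E(a)\,d\mu$, so we regard $\Prob(K)$ as a subset of the tracial state space $T(\M)$. The \emph{fibre} at $\lambda\in K$ is $\M_\lambda=\pi_\lambda(\M)''$, where $\pi_\lambda$ is the GNS representation of $\tau_\lambda=E(\cdot)(\lambda)$. The bundle is \emph{factorial} if all fibres are factors, or equivalently if $\Prob(K)$ is a face of $T(\M)$ \cite[Proposition 2.2]{Va}.

Let $\M_i$ $(i\in I)$ be $W^*$-bundles over $K_i$ and let $\U$ be an ultrafilter on $I$. The \emph{ultraproduct} $\prod^\U\M_i$ is the algebra of bounded families $(a_i)$ modulo those with $\lim_\U\|a_i\|_{2,K_i}=0$. Its \emph{limit traces} are the traces $(a_i)\mapsto\lim_\U\tau_{\mu_i}(a_i)$ with $\mu_i\in\Prob(K_i)$. It is a $W^*$-bundle over the ultracoproduct $K$ of the $K_i$, and $\Prob(K)$ is the weak$^*$ closure of the limit traces \cite[Proposition 2.4 and \S5.2]{Va}. So the ultraproduct is factorial if and only if this closure is a face.

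\subsection*{Previously known results}

\emph{Ultraproducts.} Vaccaro \cite[Theorem 1.3]{Va} proved that if the $\M_i$ are factorial and $\sup_i\dim K_i<\infty$, then the limit traces are dense in $T(\prod^\U\M_i)$. He also gave a non-factorial ultraproduct of bundles with fibre $M_2$, using the algebras of \cite{PP}, and asked whether factoriality can fail in type II$_1$. Without a dimension bound, density is known under regularity hypotheses, such as exactness with $\mathcal Z$-stability \cite{Oz} or complemented partitions of unity (CPoU) \cite{TC}. See \cite{APRT} for norm ultraproducts.

\emph{The trace problem} \cite[Question 1.1]{TC} asks, in the case of bundles, whether $T(\M)=\Prob(K)$ for every factorial $\M$. Evington \cite{Ev} proved this in type II$_1$ under CPoU, in particular under property $\Gamma$. Evington and Tikuisis \cite{ET} obtained real rank zero and stable rank one under the same hypothesis; see \cite{Reg} for a general study of regularity. Without regularity hypotheses, Farah and Vaccaro \cite{FV} solved the problem for \emph{trivial} bundles with II$_1$ fibre and $\dim K\le1$. They proved comparison of projections for those bundles, and for trivial bundles with $\dim K<\infty$ and fibre of the form $N\bar\otimes L(\mathbb F_\infty)$. They left real rank zero open.

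\emph{The triviality problem} asks whether a $\|\cdot\|_{2,K}$-separable bundle whose fibres are all the hyperfinite II$_1$ factor $\R$ must be the trivial bundle $C_\sigma(K,\R)$ of bounded $\|\cdot\|_2$-continuous functions. Ozawa \cite[Corollary 16]{Oz} proved this when $\dim K<\infty$, and Evington and Pennig \cite{EP} proved it for locally trivial bundles. Mommaerts \cite{Mo} found a bundle that is not locally trivial although its fibres are isomorphic to one fixed factor. Toms \cite{To} constructed a simple AH algebra without uniform property $\Gamma$, and \cite{To,KT} identify quadratic dimension growth as the threshold for that property. The case of $W^*$-bundles with fibre $\R$ is recorded as open in \cite{Reg}.

\subsection*{New results}

Let $d\ge0$ be an integer and $n\in\{1,2,\dots,\infty\}$. A factorial $W^*$-bundle over $K$ is \emph{of class $(d,n)$} if $\dim K\le d$ and each fibre is either a II$_1$ factor or a matrix algebra $M_\nu$ with $\nu\ge n$. Thus $n=1$ imposes no restriction on the fibres, and $n=\infty$ means that they are all II$_1$ factors. We set $d/\infty=0$.

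\begin{mainthm}\label{A}
Fix an ultrafilter $\U$ on $I$ and pairs $(d_i,n_i)_{i\in I}$ as above. Put
\[
\rho=\lim_\U\frac{d_i}{n_i^2}\in[0,\infty].
\]
\begin{enumerate}
\item The limit traces are weak$^*$ dense in $T(\prod^\U\M_i)$ for every choice of bundles $\M_i$ of class $(d_i,n_i)$ if and only if $\rho=0$ or $\lim_\U d_i<\infty$.
\item The ultraproduct $\prod^\U\M_i$ is factorial for every such choice if and only if $\rho<\infty$.
\end{enumerate}
\end{mainthm}

Vaccaro's theorem is the case $\lim_\U d_i<\infty$ of (1). Theorem \ref{A} shows that its two conclusions have different thresholds, and that for II$_1$ fibres no uniform bound on the dimensions is needed.

For II$_1$ fibres we can also allow many infinite-dimensional bases. A space is a \emph{$C$-space} if for every sequence $\V_0,\V_1,\dots$ of open covers there are families $\W_k$ of pairwise disjoint open sets such that each member of $\W_k$ lies in a member of $\V_k$ and $\bigcup_k\W_k$ is a cover. Examples are finite-dimensional compact Hausdorff spaces, and compact metric spaces that are countable unions of finite-dimensional subspaces \cite{AG}.

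\begin{mainthm}\label{B}
Let $\M$ be a factorial $W^*$-bundle over $K$.
\begin{enumerate}
\item If $\dim K<\infty$, then $T(\M)=\Prob(K)$.
\item If $K$ is a $C$-space and all fibres are II$_1$ factors, then $T(\M)=\Prob(K)$, and $\M$ has real rank zero and stable rank one. Moreover, if $p,q\in\M$ are projections with $E(p)\le E(q)$, then $p$ is Murray--von Neumann subequivalent to $q$.
\item The limit traces are dense in the trace space of every ultraproduct of bundles as in \textup{(2)}.
\end{enumerate}
\end{mainthm}

Some hypothesis on the base is necessary, even for hyperfinite fibres.

\begin{mainthm}\label{C}
There is a $\|\cdot\|_{2,K}$-separable $W^*$-bundle $\M$ over a compact metrizable space $K$, with all fibres isomorphic to $\R$, such that:
\begin{enumerate}
\item there is a unital $*$-homomorphism $\M\to\C$, and consequently $T(\M)\neq\Prob(K)$ and $\M$ is not a trivial bundle;
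\item for every free ultrafilter $\omega$ on $\N$, the ultrapower $\M^\omega$ is not factorial.
\end{enumerate}
\end{mainthm}

This answers Vaccaro's type II$_1$ question, and settles the trace problem and the triviality problem in the negative.

\subsection*{Methods and their sources}
The positive results rest on Proposition \ref{generic}, which says that a norm-generic element has almost maximal rank in all fibres at once. Its proof combines Uspenskij's selection argument \cite{Us}, row reduction as in stable rank theory \cite{Ri}, and the codimension of determinantal varieties. That codimension is also the source of the quadratic scale in \cite{To}. Selection theorems were applied to trivial bundles in \cite{FV}, and the use of comparison to identify all traces appears in \cite{NR,Ev}.

The examples use forced zeros of sections, in the tradition of \cite{DD,PP,Vi,RR,To}. To keep the obstruction in II$_1$ fibres, we use a compact group action on $\R$ with finite multiplicities, together with the Borsuk--Ulam theorem for products of spheres \cite{FH,Ra}.

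\section{Preliminaries}

Write $a(\lambda)=\pi_\lambda(a)$, and write $\tau_\lambda$ also for the trace on $\M_\lambda$. Since $E$ is faithful, $\|a\|=\sup_\lambda\|a(\lambda)\|$. The algebra $M_m(\M)$ is a $W^*$-bundle over $K$ with expectation $E\circ(\tr_m\otimes\mathrm{id})$ and fibres $M_m(\M_\lambda)$. All matrix traces are normalized.

The map $\pi_\lambda\colon\M\to\M_\lambda$ is onto \cite[Theorem 11]{Oz}. We recall the argument, which needs no separability. Given a contraction $x\in\M_\lambda$, choose contractions $a_k\in\M$ with $\|a_k(\lambda)-x\|_2<2^{-k-1}$. Put $b_1=a_1$ and $b_{k+1}=f_ka_{k+1}+(1-f_k)b_k$. Here $f_k\colon K\to[0,1]$ is continuous, equals $1$ at $\lambda$, and vanishes outside $\{\lambda':\|a_{k+1}(\lambda')-b_k(\lambda')\|_2<2^{-k}\}$. The contractions $b_k$ converge in $\|\cdot\|_{2,K}$ to a lift of $x$.

For $x$ in a finite factor, let $\rk x$ be the trace of the support projection of $x^*x$. Then $\rk x^*=\rk x$ and $\rk(axb)\le\rk x$. For $a\in\M$ put $\rk_\lambda a=\rk a(\lambda)$. With $g_k(t)=\min(kt,1)$ we have $\rk_\lambda a=\sup_k\tau_\lambda(g_k(a^*a))$. Hence $(\lambda,a)\mapsto\rk_\lambda a$ is lower semicontinuous on $K\times(\M,\|\cdot\|)$.

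We use two standard facts about a nonempty closed convex set $X\subseteq T(A)$, where $A$ is a unital $C^*$-algebra.
\begin{itemize}
\item[(T1)] A trace $\sigma$ lies in $X$ if and only if $\sigma(a)\le\max_{\tau\in X}\tau(a)$ for every positive contraction $a$. This is the Hahn--Banach theorem.
\item[(T2)] $X$ is a face if and only if it contains every $\sigma\in T(A)$ such that $\sigma\le C\tau$ for some $\tau\in X$ and $C>1$. Indeed, $\sigma\le C\tau$ means that $\tau=C^{-1}\sigma+(1-C^{-1})\sigma'$ with $\sigma'\in T(A)$.
\end{itemize}

We also use the \emph{colouring theorem} \cite[Lemma 3.2]{BK}. If $K$ is compact Hausdorff and $\dim K\le d$, then every open cover of $K$ has a finite open refinement $\W_0\cup\dots\cup\W_d$ in which each $\W_j$ consists of pairwise disjoint sets.

\section{The rank of a generic element}

In this section $C^*$-algebras carry the norm topology. A $k$-connected space is understood to be nonempty, and $(-1)$-connected just means nonempty. The first lemma is a compact form of Uspenskij's selection theorem \cite{Us}. We include a proof.

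\begin{lemma}\label{selection}
Let $K$ be compact Hausdorff, $Y$ a normed space, and $\Omega\subseteq K\times Y$ an open set with slices $\Omega_\lambda\subseteq Y$. Suppose that either
\begin{enumerate}
\item $\dim K\le d$ and every $\Omega_\lambda$ is $(d-1)$-connected, or
\item $K$ is a $C$-space and every $\Omega_\lambda$ is $k$-connected for all $k$.
\end{enumerate}
Then there is a continuous $F\colon K\to Y$ with $F(\lambda)\in\Omega_\lambda$ for all $\lambda$.
\end{lemma}

\begin{proof}
We construct finite open covers $\V_k$ of $K$, for $0\le k\le d$ in case (1) and for all $k\ge0$ in case (2). Let $\Sigma_k$ be the following simplicial complex on the vertex set $\V_0\sqcup\dots\sqcup\V_k$. A set $s$ of vertices is a simplex if it has at most one member in each $\V_j$ and $K_s:=\bigcap_{V\in s}\overline V$ is nonempty. Along with the covers we construct continuous maps $\phi_k\colon|\Sigma_k|\to Y$, each extending the previous one, such that
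\begin{equation}\label{carrier}
K_s\times\phi_k(|s|)\subseteq\Omega\qquad(s\in\Sigma_k).
\end{equation}

Start with $\Sigma_{-1}=\emptyset$, and suppose that stage $k-1$ is complete. For $\lambda\in K$, let $\Sigma(\lambda)$ be the subcomplex of those $s\in\Sigma_{k-1}$ with $\lambda\in K_s$. It has dimension at most $k-1$, and $\phi_{k-1}$ maps it into the $(k-1)$-connected space $\Omega_\lambda$. So this restriction extends to a map $\psi_\lambda$ from the cone over $|\Sigma(\lambda)|$ into $\Omega_\lambda$. (The cone over the empty complex is a point.)

The image of $\psi_\lambda$ is compact. Hence $\lambda$ has an open neighbourhood $V_\lambda$ such that $\overline{V_\lambda}\times\operatorname{im}\psi_\lambda\subseteq\Omega$, and such that $\overline{V_\lambda}\cap\overline V=\emptyset$ for every earlier vertex $V$ with $\lambda\notin\overline V$. Let $\V_k$ be a finite subcover of $\{V_\lambda\}$. The link of a new vertex $V_\lambda$ is contained in $\Sigma(\lambda)$. We may therefore define $\phi_k$ on its star by $\psi_\lambda$, with $V_\lambda$ as the cone point. This gives \eqref{carrier}.

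There are now an integer $m$ and open sets $W_V\subseteq V$, for $V\in\V_0\sqcup\dots\sqcup\V_m$, which cover $K$ and are pairwise disjoint as $V$ ranges over any one $\V_j$. In case (1), take $m=d$ and apply the colouring theorem to a common refinement of $\V_0,\dots,\V_d$. In case (2), use the definition of a $C$-space and compactness. In both cases, assign each set of colour $j$ to a member of $\V_j$ containing it, and merge the sets assigned to the same member.

Let $(h_V)$ be a partition of unity subordinate to $(W_V)$. For each $\lambda$, the set $s=\{V:h_V(\lambda)>0\}$ is a simplex with $\lambda\in K_s$. By \eqref{carrier}, $F(\lambda)=\phi_m(\sum_Vh_V(\lambda)V)$ is as required.
\end{proof}

\begin{lemma}\label{rowreduction}
Let $N$ be a II$_1$ factor, $Q=[0,1]^t$, and $\delta>0$. Every continuous $f\colon Q\to N$ can be uniformly approximated by continuous maps $f'$ with $\rk f'(x)>1-\delta$ for all $x\in Q$. If $f$ is self-adjoint, then $f'$ can be taken self-adjoint.
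\end{lemma}

\begin{proof}
Choose $\ell>t+2$ with $(t+2)/\ell<\delta$. Write $N=M_\ell(N_0)$ and $A=C(Q,N_0)$, so that $f\in M_\ell(A)$.

We first show that any $v_0,\dots,v_t\in A$ can be perturbed by at most $\e$ so as to generate $A$ as a left ideal. Take a coloured cover $\W_0\cup\dots\cup\W_t$ of $Q$ on whose members each $v_j$ oscillates by less than $\e/2$. Take continuous $h_W\colon Q\to[0,1]$, supported in $W$, such that at each point some $h_W$ equals $1$. Invertibles are dense in the finite von Neumann algebra $N_0$, so for $W\in\W_j$ there is an invertible $u_W\in N_0$ within $\e$ of $v_j$ on $W$. Put
\[
v_j'=v_j+\sum_{W\in\W_j}h_W(u_W-v_j).
\]
At each point some $v'_j$ is invertible. Thus $\sum_j(v_j')^*v_j'$ is invertible in $A$, as needed.

Call $h\in M_\ell(A)$ \emph{$j$-reduced} if $h_{s+1,s}=1$ and $h_{r,s}=0$ whenever $s\le j$ and $r>s+1$. We claim that for $0\le j\le\ell-t-2$ there are $f'$ arbitrarily close to $f$, self-adjoint if $f$ is, and $g\in GL_\ell(A)$ such that $gf'g^*$ is $j$-reduced. The case $j=0$ is vacuous.

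Suppose that $h=gf'g^*$ is $(j-1)$-reduced. Column $j$ has at least $t+2$ entries below the diagonal. Perturb the last $t+1$ of them so that they generate $A$ as a left ideal. In the self-adjoint case, also make the adjoint changes in row $j$. The first $j-1$ columns are unaffected. Since $g$ is fixed, this amounts to an arbitrarily small change of $f'$.

By adding left multiples of the last $t+1$ rows to row $j+1$, we can make the $(j+1,j)$ entry equal to $1$. We then clear the entries below it. These operations are left multiplication by an invertible matrix $g_1=1_j\oplus g_2$. They do not change the first $j-1$ columns, which vanish below row $j$. Right multiplication by $g_1^*$ does not change the first $j$ columns. Hence $g_1hg_1^*$ is $j$-reduced, which proves the claim.

In a $j$-reduced matrix, the submatrix with rows $2,\dots,j+1$ and columns $1,\dots,j$ is triangular with unit diagonal, hence invertible. Taking $j=\ell-t-2$ gives $\rk f'(x)\ge j/\ell>1-\delta$.
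\end{proof}

\begin{proposition}\label{generic}
Let $\M$ be a factorial $W^*$-bundle over $K$ and let $b,c\in\M_+$. Assume one of the following.
\begin{itemize}
\item[(a)] $\M$ is of class $(d,n)$ with $n<\infty$, and $\eta=\sqrt{d/2}\,/n$.
\item[(b)] $\dim K\le d$, $\eta=0$, and $2\nu\,|\rk_\lambda c-\rk_\lambda b|\ge d$ whenever $\M_\lambda\cong M_\nu$.
\item[(c)] $K$ is a $C$-space, all fibres are II$_1$ factors, and $\eta=0$.
\end{itemize}
Then the elements $y\in\M$ satisfying
\[
\rk_\lambda(cyb)\ge\min(\rk_\lambda b,\rk_\lambda c)-\eta\qquad\text{for all }\lambda\in K
\]
are norm dense in $\M$. In case \textup{(c)} with $b=c=1$, the self-adjoint such $y$ are dense in $\M_{sa}$.
\end{proposition}

\begin{proof}
Put $s(\lambda)=\min(\rk_\lambda b,\rk_\lambda c)$. The continuous functions
\[
r_k=\min\bigl(E(g_k(b)),E(g_k(c))\bigr)-\eta-1/k
\]
are strictly smaller than $s-\eta$ and converge to it pointwise. Fix $r=r_k$ and let
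\[
\Omega=\{(\lambda,y)\in K\times\M:\rk_\lambda(cyb)>r(\lambda)\}.
\]
This set is open. Since $K$ is compact, $O=\bigcap_\lambda\Omega_\lambda$ is open in $\M$. By Baire's theorem it suffices to show that $O$ is dense.

\smallskip
\emph{Step 1. Fix $\lambda$, and let $t\le d$ (in case \textup{(c)}, let $t$ be arbitrary). Then every continuous map $[0,1]^t\to\M$ is a uniform limit of continuous maps into $\Omega_\lambda$.}

Let $N=\M_\lambda$. The $*$-homomorphism $C([0,1]^t,\M)\to C([0,1]^t,N)$ is onto, so small perturbations lift to small perturbations. It is therefore enough to perturb a map $f\colon[0,1]^t\to N$. Let $p$ and $q$ be the support projections of $c(\lambda)$ and $b(\lambda)$. Then $\rk(c(\lambda)yb(\lambda))=\rk(pyq)$ for $y\in N$.

Suppose that $N$ is a II$_1$ factor. If $s(\lambda)=0$, then $r(\lambda)<0$ and there is nothing to prove. Otherwise choose a partial isometry $v$ with $vv^*\le p$ and $q':=v^*v\le q$, where $q'$ has trace $s(\lambda)$. Lemma \ref{rowreduction}, applied in $q'Nq'$, gives an arbitrarily small continuous $h\colon[0,1]^t\to q'Nq'$ such that $v^*fq'+h$ has rank greater than $r(\lambda)$ everywhere, the rank being computed in $N$. Since $v^*fq'+h=v^*\bigl(p(f+vh)q\bigr)q'$, the map $f+vh$ works.

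Suppose that $N=M_\nu$. Then $pNq$ is the space of complex $\alpha\times\beta$ matrices, where $\alpha=\nu\rk_\lambda c$ and $\beta=\nu\rk_\lambda b$. The matrices of ordinary rank $\min(\alpha,\beta)-j$ form a smooth submanifold of real codimension
\[
2j\,(j+|\alpha-\beta|).
\]
The set $Z=\{z\in pNq:\rk z\le r(\lambda)\}$ is a finite union of such manifolds, all with $j>\eta\nu$. Their codimensions exceed $d$. Indeed, in case (a) we have $2j^2>2\eta^2\nu^2\ge d$, and in case (b) we have $j\ge1$ and $2|\alpha-\beta|\ge d$.

We may assume that $f$ is polynomial. As $t\le d$, the set $\{z-pf(x)q:z\in Z,\ x\in[0,1]^t\}$ has measure zero in $pNq$. For any small $h\in pNq$ outside this set, $f+h$ works.

\smallskip
\emph{Step 2. The set $O$ meets every open ball $B\subseteq\M$.}

By Step 1 with $t=0$, each $B\cap\Omega_\lambda$ is nonempty. Let $t\ge1$ be as in Step 1, and let $f\colon\partial[0,1]^t\to B\cap\Omega_\lambda$ be continuous. Extend $f$ to a map $[0,1]^t\to B$ by convexity, and approximate the extension by a map $f'$ into $B\cap\Omega_\lambda$. If the approximation is close enough, the linear homotopy from $f$ to $f'|_{\partial[0,1]^t}$ stays in the open set $B\cap\Omega_\lambda$. So $f$ is null-homotopic there.

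Lemma \ref{selection} thus applies to $\Omega\cap(K\times B)$. It gives a continuous $F\colon K\to B$ whose graph lies in $\Omega$. By compactness, every map sufficiently uniformly close to $F$ also has its graph in $\Omega$. We may therefore assume that $F(\lambda)=\sum_jh_j(\lambda)y_j$, where $(h_j)$ is a finite partition of unity and $y_j\in B$.

Using $C(K)\subseteq\M$, put $y=\sum_jh_jy_j\in\M$. Then $y(\lambda)=\pi_\lambda(F(\lambda))$ for all $\lambda$, so $y\in O$. If $y_B$ is the centre of $B$, a fibrewise estimate gives $\|y-y_B\|\le\max_j\|y_j-y_B\|$. Hence $y\in B$.

\smallskip
For the last assertion, run the same proof in the real Banach space $\M_{sa}$. In Step 1 take $v=1$ and use the self-adjoint part of Lemma \ref{rowreduction}.
\end{proof}

\section{The positive results}

\begin{lemma}\label{polar}
Let $\M$ be a factorial $W^*$-bundle, $b\in\M$ a positive contraction, $q\in\M$ a projection, and $\eta\ge0$. Suppose that $z=qyb$, with $y\in\M$, satisfies $\rk_\lambda z\ge\rk_\lambda b-\eta$ for all $\lambda$. Then there is $w\in\M$ with
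\[
ww^*\le q,\qquad w^*w\le b,\qquad\|E(b-w^*w)\|\le2\eta.
\]
If $\eta=0$, we can arrange that $w(\lambda)=v_\lambda b(\lambda)^{1/2}$, where $z(\lambda)=v_\lambda|z(\lambda)|$ is the polar decomposition.
\end{lemma}

\begin{proof}
Put $x_k=z(z^*z+1/k)^{-1/2}$ and $w_k=x_kb^{1/2}$. Since $x_k=qx_k$ is a contraction, $w_kw_k^*\le q$ and $w_k^*w_k\le b$. The elements $(x_k^*x_k)(\lambda)$ increase to $v_\lambda^*v_\lambda$, which is a subprojection of the support $s_\lambda$ of $b(\lambda)$. Hence the continuous functions $\phi_k=E(b-w_k^*w_k)\ge0$ decrease pointwise to
\[
\tau_\lambda\bigl(b(\lambda)(s_\lambda-v_\lambda^*v_\lambda)\bigr)\le\rk_\lambda b-\rk_\lambda z\le\eta.
\]
For $\e>0$, the increasing open sets $\{\phi_k<\eta+\e\}$ cover $K$. Compactness gives $\lim_k\|\phi_k\|\le\eta$. If $\eta>0$, take $w=w_k$ for large $k$.

Suppose that $\eta=0$. We have $x_k(\lambda)=v_\lambda|x_k(\lambda)|$, and $(1-t)^2\le1-t^2$ on $[0,1]$. Therefore
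\[
\|v_\lambda b(\lambda)^{1/2}-w_k(\lambda)\|_2^2
\le\tau_\lambda\bigl(b^{1/2}(1-|x_k|)^2b^{1/2}\bigr)\le\phi_k(\lambda),
\]
which tends to $0$ uniformly in $\lambda$. So the contractions $w_k$ converge in $\|\cdot\|_{2,K}$ to some $w\in\M$ with $w(\lambda)=v_\lambda b(\lambda)^{1/2}$. Since now $v_\lambda^*v_\lambda=s_\lambda$, we get $w^*w=b$ and $ww^*\le q$.
\end{proof}

The next inequality replaces the commutator lemma of \cite{Va}. In cases (a) and (c), the number of commutators is not tied to the dimension of the base.

\begin{proposition}\label{key}
Let $\M$ be a factorial $W^*$-bundle over $K$, let $a\in\M$ be a positive contraction, and let $m\ge1$. In each of the cases below there are a positive contraction $e\in\M$ and contractions $w_{rs}\in\M$ such that
\begin{equation}\label{keyineq}
a\le\Bigl(\|E(a)\|+\frac{D+2}{m}\Bigr)1+e+\frac1m\sum_{r,s=1}^m[w_{rs}^*,w_{rs}].
\end{equation}
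\begin{itemize}
\item[(a)] If $\M$ is of class $(d,n)$, we can take $D=0$ and $\|E(e)\|\le\sqrt{2d}/(mn)$.
\item[(b)] If $\dim K\le d$, we can take $D=d$ and $e=0$.
\item[(c)] If $K$ is a $C$-space and all fibres are II$_1$ factors, we can take $D=0$ and $e=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Case (a) with $n=\infty$ is contained in (c), so in (a) we assume $n<\infty$.

For $1\le j\le m$, let $h_j\colon[0,1]\to[0,1]$ be $0$ on $[0,\frac{j-1}m]$, be $1$ on $[\frac jm,1]$, and be linear in between. Then $\frac1m\sum_jh_j(t)=t$, and $h_j(t)>0$ for exactly $\lceil mt\rceil$ indices $j$. Put $\alpha=\|E(a)\|$ and
\[
b=\operatorname{diag}(h_1(a),\dots,h_m(a))\in M_m(\M).
\]
Then $(\tr_m\otimes\mathrm{id})(b)=a$, and $\rk_\lambda b\le\tau_\lambda(a)+1/m\le\alpha+1/m$.

Let $k=\lceil m\alpha\rceil+1+D$, so that $k/m\le\alpha+(D+2)/m$. If $k\ge m$, then \eqref{keyineq} holds with $e=w_{rs}=0$. Otherwise let $q=1_k\oplus0_{m-k}\in M_m(\M)$. Then
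\[
\rk_\lambda q-\rk_\lambda b\ge D/m\qquad(\lambda\in K).
\]

Apply the corresponding case of Proposition \ref{generic} to $b$ and $c=q$ in $M_m(\M)$. In case (a), this bundle is of class $(d,mn)$, so $\eta=\sqrt{d/2}/(mn)$. In case (b), its matrix fibres $M_\nu$ have $\nu\ge m$, so the rank hypothesis holds and $\eta=0$. In case (c), $\eta=0$.

Lemma \ref{polar} now gives a contraction $w=(w_{rs})\in M_m(\M)$ with $ww^*\le q$ such that $e'=b-w^*w$ is a positive contraction whose expectation has norm at most $2\eta$. Thus
\[
b\le q+e'+(w^*w-ww^*).
\]
Apply the unital positive map $\tr_m\otimes\mathrm{id}$ and put $e=(\tr_m\otimes\mathrm{id})(e')$. This gives \eqref{keyineq} with $\|E(e)\|\le2\eta$. If $\eta=0$, then $e=0$ because $E$ is faithful.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{A}]
Let $\M=\prod^\U\M_i$, and let $X$ be the closure of the convex set of limit traces. Let $a\in\M$ be a positive contraction, represented by positive contractions $a_i$. Then
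\[
\alpha:=\max_{\tau\in X}\tau(a)=\lim_\U\|E_i(a_i)\|.
\]
Fix $m$ and apply Proposition \ref{key}(a) to each $a_i$. There are $m^2$ commutators of contractions for every $i$, so \eqref{keyineq} passes to $\M$. We obtain a positive contraction $e=(e_i)\in\M$ with $\lim_\U\|E_i(e_i)\|\le\sqrt{2\rho}/m$ and
\begin{equation}\label{traceineq}
\sigma(a)\le\alpha+\frac2m+\sigma(e)\qquad\text{for all }\sigma\in T(\M).
\end{equation}

If $\rho=0$, then $e=0$ in $\M$, because $\|e_i\|_{2,K_i}^2\le\|E_i(e_i)\|$. Letting $m\to\infty$ in \eqref{traceineq} and using (T1) gives $T(\M)=X$.

If $\rho<\infty$ and $\sigma\le C\tau$ with $\tau\in X$, then $\sigma(e)\le C\sqrt{2\rho}/m$. Letting $m\to\infty$ gives $\sigma\in X$ by (T1). So $X$ is a face by (T2).

If $\lim_\U d_i=d<\infty$, then $d_i=d$ for $\U$-almost all $i$. Using Proposition \ref{key}(b) instead, we get $\sigma(a)\le\alpha+(d+2)/m$ for all $\sigma\in T(\M)$ and all $m$. Hence $T(\M)=X$.
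\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply any $\sigma\in T(\M)$ to \eqref{keyineq}, in case (b) or (c), and let $m\to\infty$. This gives $\sigma(a)\le\|E(a)\|$ for every positive contraction $a$. By (T1), $\sigma\in\Prob(K)$. This proves (1) and the first assertion of (2). Passing case (c) of \eqref{keyineq} to an ultraproduct, as above, proves (3).

Let $\M$ be as in (2). If $p,q$ are projections with $E(p)\le E(q)$, apply Proposition \ref{generic}(c) with $b=p$ and $c=q$. Lemma \ref{polar} then gives $w$ with $w^*w=p$ and $ww^*\le q$.

By Proposition \ref{generic}(c), the elements $y$ with $\rk_\lambda y=1$ for all $\lambda$ are dense in $\M$, and the self-adjoint ones are dense in $\M_{sa}$. For such $y$, Lemma \ref{polar} with $b=q=1$ gives a unitary $w\in\M$ with $y=w|y|$. It is self-adjoint if $y$ is. For $\e>0$, the element $y+\e w=w(|y|+\e)$ is invertible. Thus $\M$ has stable rank one and real rank zero.
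\end{proof}

\section{Sharpness of the thresholds}

For $1\le k\le n<\infty$, fix a projection $p_k\in M_{2n}$ of ordinary rank $k$. Put $u_k=1-2p_k$ and
\[
A(d,n,k)=\{f\in C(S^d,M_{2n}):f(-x)=u_kf(x)u_k\text{ for all }x\}.
\]
With $E(f)([x])=\tr f(x)$, this is a $W^*$-bundle over $\RP^d$. Completeness holds because the uniform $2$-norm is equivalent to the operator norm. Every fibre is $M_{2n}$: block diagonal matrices give constant sections, and a block off-diagonal matrix $z$ is the value at $x$ of the section $y\mapsto\langle y,x\rangle z$.

For $f\in A(d,n,k)$, the function $p_kf(1-p_k)$ is odd. It takes values in a real vector space of dimension $2k(2n-k)\le4kn$. The Borsuk--Ulam theorem therefore gives the following.
\begin{itemize}
\item[(BU)] If $4tkn\le d$, then for any $t$ self-adjoint elements of $A(d,n,k)$ there is $x\in S^d$ at which all of them commute with $p_k$.
\end{itemize}

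\begin{proof}[Proof of necessity in Theorem \ref{A}]
Suppose that $\rho>0$ and $\lim_\U d_i=\infty$; the second condition is automatic if $\rho=\infty$. We construct an ultraproduct in which the limit traces are not dense, and which is not factorial if $\rho=\infty$.

Since $\rho>0$, we may discard a set of indices not in $\U$ and assume that all $n_i$ are finite. If $\rho<\infty$, then $\lim_\U n_i=\infty$. Let
\[
\M_i=\bigoplus_{k=1}^{n_i}A(d_i,n_i,k),\qquad q_i=(p_1,\dots,p_{n_i})\in\M_i.
\]
Then $\M_i$ is a bundle of class $(d_i,n_i)$ over a finite disjoint union of copies of $\RP^{d_i}$. Let $\M=\prod^\U\M_i$ and $q=(q_i)$, and let $X$ be the closure of the limit traces. Every $\tau\in X$ satisfies $\tau(q)\le1/2$.

Let $F\subseteq\M_{sa}$ be a finite set with $t$ elements, and fix self-adjoint representatives for them. If $\rho=\infty$, put $\delta=1$. Otherwise choose $\delta\in(0,1]$ with $4t\delta<\rho$. Put $k_i=\lceil\delta n_i\rceil$. In both cases $\lim_\U k_i/n_i=\delta$, so $4tk_in_i\le d_i$ for $\U$-almost all $i$.

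For those $i$, (BU) gives a point $x_i$ in the sphere of the $k_i$-th summand such that $a_i(x_i)$ commutes with $p_{k_i}$ for all $a\in F$. Define
\[
\tau_F(a)=\lim_\U\tr(a_i(x_i)),\qquad
\phi_F(a)=\lim_\U\frac{\tr(p_{k_i}a_i(x_i))}{\tr(p_{k_i})}.
\]
Then $\tau_F\in X$. As $\tr(p_{k_i})\ge\delta/2$, the functional $\phi_F$ is a well-defined state on $\M$, and $\phi_F\le(2/\delta)\tau_F$. Moreover $\phi_F(q)=1$, and $\phi_F(ab)=\phi_F(ba)$ for all $a\in F$ and $b\in\M$.

Direct the finite sets $F$ by inclusion, and let $(\sigma,\tau)$ be a weak$^*$ cluster point of the net $(\phi_F,\tau_F)$. Then $\sigma$ is a tracial state with $\sigma(q)=1$, so $\sigma\notin X$. If $\rho=\infty$, then $\delta=1$ for every $F$. In that case $\sigma\le2\tau$ with $\tau\in X$, so $X$ is not a face by (T2).
\end{proof}

\section{A bundle of hyperfinite factors with a character}

Let $G=\prod_{k\ge1}\{\pm1\}$. For a finite set $S$ of positive integers, put $\chi_S(g)=\prod_{k\in S}g_k$. The group $G$ acts on any product of spheres $\prod_{k\ge1}S^{d_k}$ by $(gy)_k=g_ky_k$. For finite products, the following Borsuk--Ulam theorem is classical; see \cite{FH,Ra}.

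\begin{lemma}\label{productBU}
Let $Y=\prod_{k\ge1}S^{d_k}$ with all $d_k\ge1$. Let $(f_\gamma)$ be a family of continuous real functions on $Y$ with $f_\gamma(gy)=\chi_{S_\gamma}(g)f_\gamma(y)$, where each $S_\gamma$ is finite and nonempty. Suppose that for every $k$,
\[
m_k:=\#\{\gamma:\max S_\gamma=k\}\le d_k.
\]
Then the $f_\gamma$ have a common zero.
\end{lemma}

\begin{proof}
By compactness of $Y$, it suffices to treat the finitely many $\gamma$ with $\max S_\gamma\le r$, for each $r$. Fix the coordinates after the $r$-th arbitrarily. Then $f_\gamma$ is a section of the real line bundle $\bigotimes_{k\in S_\gamma}L_k$ over $P=\prod_{k\le r}\RP^{d_k}$, where $L_k$ is the tautological bundle of the $k$-th factor. The direct sum of these line bundles has top Stiefel--Whitney class
\[
\prod_\gamma\Bigl(\sum_{k\in S_\gamma}x_k\Bigr)\ \in\ H^*(P;\mathbb F_2)
=\mathbb F_2[x_1,\dots,x_r]/(x_1^{d_1+1},\dots,x_r^{d_r+1}).
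\]
In the lexicographic order with $x_r>\dots>x_1$, the leading monomial of this polynomial is $\prod_{k\le r}x_k^{m_k}$, with coefficient $1$. Since $m_k\le d_k$, it belongs to the monomial basis of the quotient. So the class is nonzero. A vector bundle with nonzero top Stiefel--Whitney class has no nowhere vanishing section \cite[\S4]{MS}. Hence the $f_\gamma$ under consideration have a common zero.
\end{proof}

\subsection*{The building blocks}
Write $\R=\bar\bigotimes_{k\ge1}M_2$. Fix $j\ge1$, and put
\[
\ell_j=2^{j+1}+1,\qquad N_j=M_{\ell_j}\otimes\R\cong\R,\qquad
D_j=(\C\oplus M_{2^j}\oplus M_{2^j})\otimes1\subseteq N_j.
\]
Let $\tau$ denote the trace on $N_j$ and on $\R$. Let $p_j=(1\oplus0\oplus0)\otimes1$ and $q_j=(0\oplus1\oplus0)\otimes1$. These are central projections of $D_j$, with $\tau(p_j)=1/\ell_j$ and $1/3\le\tau(q_j)\le1/2$.

Define a trace-preserving product action $\alpha$ of $G$ on $N_j$ as follows. The first two coordinates of $G$ act on $M_{\ell_j}$ by conjugation with $1-2p_j$ and $1-2q_j$. For $k\ge1$, coordinates $2k+1$ and $2k+2$ act on the $k$-th tensor factor $M_2$ of $\R$ by conjugation with
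$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$.
These two matrices anticommute, so the two automorphisms commute.

The identity and the three Pauli matrices form a self-adjoint orthonormal basis of $M_2$. They are eigenvectors for the four \emph{distinct} characters of $\{\pm1\}^2$. The real Hilbert space $(M_{\ell_j})_{sa}$ also has an orthonormal basis of joint eigenvectors. Taking elementary tensors in which almost all factors are $1$, we get an orthonormal basis $\mathcal E$ of $L^2(N_j,\tau)$, consisting of self-adjoint elements of $N_j$, with these properties:
\begin{itemize}
\item each $e\in\mathcal E$ satisfies $\alpha_g(e)=\chi_{S(e)}(g)e$ for a finite set $S(e)$;
\item each finite set equals $S(e)$ for at most $\ell_j^2$ elements $e$;
\item the elements $e$ with $S(e)=\emptyset$ span $D_j$.
\end{itemize}

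Put $d_k=j\,\ell_j^2\,2^{k-1}$, $Y_j=\prod_{k\ge1}S^{d_k}$ and $K_j=Y_j/G=\prod_{k\ge1}\RP^{d_k}$. Define
\[
\B_j=\{a\in C_\sigma(Y_j,N_j):a(gy)=\alpha_g(a(y))\text{ for all }g,y\},
\qquad E_j(a)([y])=\tau(a(y)).
\]
Elements of $D_j$ belong to $\B_j$ as constant functions.

\begin{proposition}\label{block}
$\B_j$ is a $\|\cdot\|_{2,K_j}$-separable $W^*$-bundle over $K_j$ with all fibres isomorphic to $\R$. For any self-adjoint $a_1,\dots,a_j\in\B_j$ there is $y\in Y_j$ such that $a_1(y),\dots,a_j(y)\in D_j$.
\end{proposition}

\begin{proof}
The scalar-valued functions in $\B_j$ form a central copy of $C(K_j)$, and $E_j$ is a faithful tracial conditional expectation onto it. A uniformly $\|\cdot\|_2$-Cauchy sequence of contractions in $\B_j$ converges uniformly to a function that is again contractive, $\|\cdot\|_2$-continuous and equivariant. So $\B_j$ is a $W^*$-bundle. It is separable in the uniform $2$-norm, being a subspace of $C(Y_j,L^2(N_j))$.

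Given $y\in Y_j$ and $e\in\mathcal E$, the function
\[
z\longmapsto\Bigl(\prod_{k\in S(e)}\langle z_k,y_k\rangle\Bigr)e
\]
belongs to $\B_j$ and takes the value $e$ at $y$. Thus evaluation at $y$ is a $*$-homomorphism $\B_j\to N_j$ with weakly dense range, and it pulls $\tau$ back to $\tau_{[y]}$. The fibre at $[y]$ is therefore $N_j\cong\R$.

Finally, for $1\le t\le j$ and $e\in\mathcal E$ with $S(e)\ne\emptyset$, put $f_{t,e}(y)=\tau(e\,a_t(y))$. These functions are continuous and real-valued, and $f_{t,e}(gy)=\chi_{S(e)}(g)f_{t,e}(y)$. There are $2^{k-1}$ sets with maximum $k$, so at most $j\ell_j^22^{k-1}=d_k$ pairs $(t,e)$ have $\max S(e)=k$. By Lemma \ref{productBU}, all the $f_{t,e}$ vanish at some $y$. Expanding $a_t(y)$ in the basis $\mathcal E$ shows that $a_t(y)\in D_j$.
\end{proof}

\subsection*{Joining the blocks}
Let $K=\{\infty\}\cup\bigsqcup_jK_j$ be the one-point compactification of the disjoint union. It is compact and metrizable. We join the $\B_j$ into a bundle over $K$ with fibre $\R$ at $\infty$.

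Let $P_j\colon\R\to M_{2^j}$ be the trace-preserving conditional expectation onto the first $j$ tensor factors. Define
\[
\theta_j\colon\R\to D_j\subseteq\B_j,\qquad\theta_j(x)=(0\oplus P_j(x)\oplus P_j(x))\otimes1.
\]
These maps are linear, $*$-preserving, and contractive for both the operator norm and the $2$-norm. We have $E_j(\theta_j(x))=(1-1/\ell_j)\tau(x)$. Since $P_j(x)\to x$ in $2$-norm and $\tau(p_j)\to0$, we also have
\begin{equation}\label{asymp}
\|\theta_j(xx')-\theta_j(x)\theta_j(x')\|_{2,K_j}\to0,\qquad\|\theta_j(1)-1\|_{2,K_j}\to0
\end{equation}
for all $x,x'\in\R$. With $\prod_j\B_j$ denoting bounded sequences, let
\[
\M=\Bigl\{a=(a_\infty,(a_j)_j)\in\R\oplus\prod_j\B_j:\ \|a_j-\theta_j(a_\infty)\|_{2,K_j}\to0\Bigr\}.
\]

By \eqref{asymp}, $\M$ is a unital $*$-subalgebra. Since the $\theta_j$ are $2$-norm contractions, $\M$ is closed in $\R\oplus\prod_j\B_j$ for the norm $\max(\|a_\infty\|_2,\sup_j\|a_j\|_{2,K_j})$. Hence it is a $C^*$-algebra whose unit ball is complete in that norm. It contains $C(K)$ centrally, via $f\mapsto(f(\infty),(f|_{K_j})_j)$.

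Let $E(a)$ be the function equal to $E_j(a_j)$ on $K_j$ and to $\tau(a_\infty)$ at $\infty$. It is continuous at $\infty$, because
\[
\|E_j(a_j)-\tau(a_\infty)\|\le\|a_j-\theta_j(a_\infty)\|_{2,K_j}+\|a_\infty\|/\ell_j\to0.
\]
Thus $E$ is a faithful tracial conditional expectation onto $C(K)$, and it induces the norm above. So $\M$ is a $W^*$-bundle over $K$.

The algebra $\M$ contains each $\B_j$ as a direct summand, and it contains $(x,(\theta_j(x))_j)$ for every $x\in\R$. It follows that every fibre, including the one at $\infty$, is isomorphic to $\R$. These elements and the $\B_j$ span a $\|\cdot\|_{2,K}$-dense subspace, so $\M$ is $\|\cdot\|_{2,K}$-separable.

\begin{proof}[Proof of Theorem \ref{C}]
(1) Let $F\subseteq\M_{sa}$ be finite and nonempty, and put $j=|F|$. By Proposition \ref{block}, there is $y\in Y_j$ with $a_j(y)\in D_j$ for all $a\in F$. Define a state on $\M$ by
\[
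\psi_F(a)=\frac{\tau(p_j\,a_j(y))}{\tau(p_j)}.
\]
Since $p_jD_j=\C p_j$, we have $p_ja_j(y)=\psi_F(a)p_j$ for $a\in F$. Hence $\psi_F(ab)=\psi_F(a)\psi_F(b)$ for all $a\in F$ and $b\in\M$. Any weak$^*$ cluster point $\psi$ of the net $(\psi_F)$ is therefore a unital $*$-homomorphism $\M\to\C$.

In particular $\psi\in T(\M)$. If $\psi=\tau_\mu$ for some $\mu\in\Prob(K)$, multiplicativity on $C(K)$ forces $\mu$ to be a point mass. The fibre at that point would then be $\C$, whereas it is $\R$. So $\psi\notin\Prob(K)$.

The trivial bundle $C_\sigma(K,\R)$ contains a unital copy of $M_2$, so it has no character. Thus $\M$ is not isomorphic to it, even as a $C^*$-algebra.

(2) Let $X$ be the closure of the limit traces on $\M^\omega$. Regard $q_j\in\B_j$ as an element of $\M$, and put $q=(q_j)_j\in\M^\omega$. Every trace in $X$ takes a value at most $1/2$ on $q$.

Write elements of $\M^\omega$ as $a=(a^{(j)})_j$ with $a^{(j)}\in\M$, so that $a^{(j)}_j\in\B_j$. Let $F\subseteq(\M^\omega)_{sa}$ be finite, and fix self-adjoint representatives. For $j\ge|F|$, Proposition \ref{block} gives $y_j\in Y_j$ with $a^{(j)}_j(y_j)\in D_j$ for all $a\in F$. Put
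\[
\tau_F(a)=\lim_{j\to\omega}\tau\bigl(a^{(j)}_j(y_j)\bigr),\qquad
\phi_F(a)=\lim_{j\to\omega}\frac{\tau\bigl(q_j\,a^{(j)}_j(y_j)\bigr)}{\tau(q_j)}.
\]
Then $\tau_F\in X$, and $\phi_F$ is a well-defined state on $\M^\omega$ with $\phi_F\le3\tau_F$ and $\phi_F(q)=1$. As $q_j$ commutes with $D_j$, we have $\phi_F(ab)=\phi_F(ba)$ for $a\in F$ and $b\in\M^\omega$.

Let $(\sigma,\tau')$ be a cluster point of the net $(\phi_F,\tau_F)$. Then $\sigma\in T(\M^\omega)$, $\tau'\in X$ and $\sigma\le3\tau'$. But $\sigma(q)=1$, so $\sigma\notin X$. By (T2), $X$ is not a face, and $\M^\omega$ is not factorial.
\end{proof}

\end{document}
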